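\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\FL}{\mathbf{L}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\FI}{\mathbf{I}}
\newcommand{\FG}{\mathbf{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Steady solutions with finite entropy production]{Far field and Liouville theorem for large steady solutions of the Boltzmann equation at every nonzero Mach number}
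\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded steady solutions of the hard sphere Boltzmann equation in three space dimensions which have finite entropy production and no vacuum. No smallness, symmetry or rate of decay is assumed. We prove that such a solution converges to a Maxwellian at infinity. If this Maxwellian moves, at subsonic, sonic or supersonic speed, the solution converges at the sharp rate $|x|^{-1}$, and its leading term is determined by five fluxes. This is the kinetic counterpart of the theorem of Finn and Babenko. We deduce a Liouville theorem in the whole space and in the half-space with specular reflection, and show that every such flow past a specular body has positive drag. For the specular boundary layer with a localized source we identify the role of the planar solvability conditions, and for small sources we prove uniqueness in the large.
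\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the steady Boltzmann equation
\begin{equation}\label{BE}
v\cdot\nabla_xF=Q(F,F),\qquad (x,v)\in\Omega\times\R^3,
\end{equation}
where $\Omega$ is the whole space, an exterior domain, or the half-space $\R^3_+=\{x=(x',x_3):x_3>0\}$. The molecules are hard spheres, so that, with $B=|(v-v_*)\cdot\omega|$,
\[
Q(G,H)=\int_{\R^3}\int_{\mathbb S^2}B\,[G(v_*')H(v')-G(v_*)H(v)]\,d\omega dv_*=:Q_+(G,H)-Q_-(G,H),
\]
\[
v'=v-[(v-v_*)\cdot\omega]\omega,\qquad v_*'=v_*+[(v-v_*)\cdot\omega]\omega .
\]
On the wall of the half-space we prescribe specular reflection with a source,
\begin{equation}\label{BC}
F(x',0,v)|_{v_3>0}=F(x',0,Rv)+F_b(x',Rv),\qquad Rv=(v_1,v_2,-v_3),
\end{equation}
where $F_b(x',v)$ vanishes for $v_3\geq0$. The entropy production is
\[
D(F)=\frac14\iiint B\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\,d\omega dv_*dv .
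\]
We call a distributional solution of \eqref{BE} a \emph{$D$-solution} if $\int_\Omega D(F)dx<\infty$ and, for some $\Lambda<\infty$,
\begin{equation}\label{class}
0\leq F(x,v)\leq\Lambda\jp v^{-14},\qquad \int_{\R^3}F(x,v)dv\geq\Lambda^{-1}\qquad\text{a.e.}
\end{equation}
Here $\jp v=(1+|v|^2)^{1/2}$, and $\Lambda$ may be arbitrarily large. We shall see that a $D$-solution has a Maxwellian limit at infinity. The scaling $F\mapsto\rho^{-1}T^{3/2}F(x/\rho,\sqrt Tv)$ preserves \eqref{BE}, so we always normalize this limit to be
\begin{equation}\label{mu}
\mu=(2\pi)^{-\frac32}e^{-|v-\fu|^2/2}.
\end{equation}
Its Mach number is $|\fu|/c_s$, with $c_s=\sqrt{5/3}$. The difference $f=F-\mu$ satisfies
\[
v\cdot\nabla_xf+\FL f=Q(f,f),\qquad \FL f=-Q(\mu,f)-Q(f,\mu).
\]
We do not divide by $\sqrt\mu$, since $F$ need not have Gaussian tails.

\smallskip

The basic question for a steady flow in an unbounded region is whether, and how, it returns to equilibrium far from the boundary. For planar layers, the linear problem was treated in \cite{BCN,CGS} and the nonlinear problem with small inflow data in \cite{UYY}; see the survey \cite{BGS}. For \eqref{BC} with small $F_b$ independent of $x'$, Golse-Perthame-Sulem \cite{GPS} constructed exponentially decaying layers under four solvability conditions. Huang-Jiang-Wang \cite{HJW} obtained them in $L^2\cap L^\infty$ for any sliding velocity $\fu=(\fu_1,\fu_2,0)$, as required by the Hilbert expansion of \cite{GHW}. Small solutions in the three-dimensional half-space are studied in \cite{SSZ,CCD}. In exterior domains, Ukai-Asano \cite{UA} constructed flows at small Mach number; see also \cite{UYZ}, Esposito-Guo-Marra \cite{EGM} and, for a gas at rest at infinity, Dong-Ni-Zhang \cite{DNZ}. These constructions are perturbative, and the decay at infinity is built into the space in which the solution is sought.

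For the incompressible Navier-Stokes equations there is a theory without smallness. By the work of Finn \cite{Fi} and Babenko \cite{Ba}, a solution with finite Dirichlet integral and nonzero velocity at infinity is asymptotic to the Oseen fundamental solution, and in the whole space it is constant; see \cite[Chapter X]{Ga}. We know of no such result for the Boltzmann equation. On a torus the $H$-theorem at once forces a steady solution to be a Maxwellian \cite{AGK}. In an unbounded region, however, entropy can be exchanged with infinity, and finite entropy production directly yields only $f\in L^6_x$. This is far from enough to exclude the exchange. Here we exclude it, and describe the far field, for every $\fu\neq0$.

\smallskip

We use the following notation. The spaces $X_j$, $Y_k$ of functions of $v$ have norms
\[
\|h\|_{X_j}=\int_{\R^3}\jp v^j|h|dv,\qquad |h|_k=\sup_v\jp v^k|h|,
\]
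and $\cH=L^2(\mu^{-1}dv)$. Suprema are essential suprema, $\|\cdot\|_p$ is the norm of $L^p_x$, and $*$ is convolution in $x$. The inverse Fourier transform of $m(\xi)$ is $\check m$, and $m(D_x)$ is convolution with $\check m$. We write $\lesssim$ for an inequality up to a constant. Let $\cN=\operatorname{span}\{\mu,v\mu,|v|^2\mu\}\subset\cH$, and let $\FP h$ be the element of $\cN$ with the same mass, momentum and energy as $h$. On $\cN$ we define
\[
\mathbf A(\xi)=\FP(v\cdot\xi)\FP,\qquad
\mathbf B(\xi)=\FP(v\cdot\xi)\FL^{-1}(\FI-\FP)(v\cdot\xi)\FP .
\]
Then $i\mathbf A+\mathbf B$ is the symbol of the steady compressible Navier-Stokes-Fourier system linearized at $\mu$; see \eqref{NSF}. Its fundamental solution at large distances is the kernel $E$ given by
\[
\widehat E=\chi\,(i\mathbf A+\mathbf B)^{-1},
\]
where $\chi$ is smooth, radial, equal to $1$ near $0$ and supported in a small ball. Another choice of $\chi$ changes $E$ by a Schwartz function. Finally, the fluxes of $F$ through a large sphere define $b\in\cN$ and $\sigma\in\R$:
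\begin{equation}\label{defb}
\int\psi\,b\,dv=\int_{|x|=r}\int\frac{v\cdot x}{r}\,\psi F\,dvdS\quad(\psi=1,v,|v|^2),\qquad
\sigma=\int\frac{|v-\fu|^2-5}{2}\,b\,dv .
\end{equation}

\begin{theorem}\label{thm1}
Let $F$ be a $D$-solution in $\{|x|>r_0\}$, $r_0\geq1$. No boundary condition is imposed. There is a Maxwellian $\mu$, normalized as in \eqref{mu}, such that $\sup_{|x|>r}|F(x)-\mu|_5\to0$ as $r\to\infty$. If $\fu\neq0$, then for all $q>2$ and $\ell<\frac43$,
\begin{align}
&|f(x)|_{14}\leq C|x|^{-1}, && \|f\|_{X_4}\in L^q_x,\label{decay}\\
&|f(x)-E(x)b|_{14}\leq C_\ell|x|^{-\ell}, && |f-Eb|_{14}\in L^2_x .\label{asym}
\end{align}
Moreover, if $\rho,T$ are the density and temperature of $F$, then
\begin{equation}\label{wake}
\log\frac{T^{3/2}}{\rho}=\frac{\sigma}{4\pi a|x|}\exp\Big(-\frac{|\fu||x|-\fu\cdot x}{2a}\Big)+O(|x|^{-\ell}),
\end{equation}
where $a>0$ is the thermal diffusivity of the gas.
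\end{theorem}

\begin{theorem}\label{thm2}
Let $F$ be a $D$-solution in $\Omega$ whose limit $\mu$ has $\fu\neq0$.
\begin{enumerate}[(1)]
\item If $\Omega=\R^3$, or if $\Omega=\R^3_+$ and \eqref{BC} holds with $F_b=0$, then $F\equiv\mu$.
\item Let $\Omega$ be the exterior of a nonempty bounded $C^1$ body with specular reflection, and let $\mathbf n$ be the normal pointing into the gas. Then the force $\mathbf F=-\int_{\partial\Omega}\int(v\cdot\mathbf n)vF\,dvdS$ on the body satisfies
\begin{equation}\label{drag}
\fu\cdot\mathbf F=\sigma=\int_\Omega D(F)dx>0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm3}
Let $\fu=(\fu_1,\fu_2,0)\neq0$. Let $F_b$ be supported in $|x'|\leq r_0$, with $\delta:=\sup_{x'}|F_b|_{14}<\infty$. Consider the $D$-solutions of \eqref{BE}, \eqref{BC} in $\R^3_+$ with limit $\mu$.
\begin{enumerate}[(1)]
\item Whatever the size of $\delta$, each of them satisfies \eqref{decay}-\eqref{wake}, where $\int v_3b\,dv=0$ and
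\begin{equation}\label{solv}
\int\psi\,b\,dv=2\iint|v_3|\,\psi F_b\,dvdx',\qquad\psi=1,v_1,v_2,|v|^2 .
\end{equation}
Suppose that $|\fu|\geq c_s$ or that $\iint v_3F_b\,dvdx'=0$. Then $f\in L^2_{x,v}$ if and only if the four integrals \eqref{solv} vanish.
\item For every $\Lambda$ there is $\delta_0(\Lambda,\fu,r_0)>0$ such that, for $\delta\leq\delta_0$, at most one of them satisfies \eqref{class} with this $\Lambda$. If in addition $F_b\geq0$ and $\Lambda\geq2+|\mu|_{14}$, there is exactly one.
\end{enumerate}
\end{theorem}

\begin{remark}
By Galilean invariance, Theorem \ref{thm2}(1) says that a hard sphere gas at rest carries no solitary travelling wave in this class, whatever its amplitude and its nonzero speed. Identity \eqref{drag} is a kinetic form of Oswatitsch's drag formula \cite{Os}. With \eqref{wake}, it shows that the rate $|x|^{-1}$ is attained by every $D$-solution with $\fu\ne0$ past a specular body. The vanishing of \eqref{solv} is the average over the wall of the solvability conditions of \cite{GPS,HJW}. For a localized source these conditions are no longer necessary for existence, but they govern square integrability.
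\end{remark}

\begin{remark}
We do not prove that $D$-solutions exist for large boundary data. For $\fu=0$ we obtain only the convergence to $\mu$. That case is the kinetic analogue of the open Liouville problem for the Navier-Stokes equations \cite[Remark X.9.4]{Ga}. The exponent $14$ has not been optimized.
\end{remark}

The proof rests on two facts. First, the entropy production acts as a Dirichlet integral for the whole distribution function, even though $F$ has no derivatives and is far from equilibrium. Second, the inverse of the macroscopic symbol belongs to weak $L^2$ for every $\fu\ne0$, including the sonic one. This is exactly the integrability needed to treat the nonlinearity as an $L^2$ potential, as in Galdi's proof of Babenko's theorem \cite{Ga}.

Section \ref{P} collects properties of the collision operator, and Section \ref{E} draws the consequences of finite entropy production. The linearized problem is solved in Section \ref{L}. The three theorems are proved in Sections \ref{M} and \ref{M2}.

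\section{Preliminary}\label{P}

We shall need the following facts; see \cite{Gl} for the standard ones.

\begin{enumerate}[(I)]
\item For hard spheres $Q_+$ is symmetric, and Carleman's formula reads
\begin{equation}\label{Car}
Q_+(G,H)(v)=2\int_{\R^3}\frac{G(\eta)}{|v-\eta|}\int_{v+(v-\eta)^\perp}H\,dS\,d\eta .
\end{equation}
We have
\begin{align}
\|Q_\pm(G,H)\|_{X_3}&\lesssim\|G\|_{X_4}\|H\|_{X_4},\label{QX}\\
|Q_\pm(G,H)|_{13}&\lesssim|G|_5|H|_{14}+|G|_{14}|H|_5,\label{QY}\\
|Q_+(G,H)|_0&\lesssim\|G\|_{X_0}^{2/3}|G|_0^{1/3}|H|_5.\label{Q0}
\end{align}
Estimate \eqref{QX} follows from the weak form of $Q_\pm$. For the gain term in \eqref{QY}, one of $|v'|,|v_*'|$ is at least $|v|/\sqrt2$. By symmetry we place that variable in the plane in \eqref{Car}. The inner integral then gives $\jp v^{-12}$ and the outer one $\jp v^{-1}$. For \eqref{Q0}, bound the inner integral by $C|H|_5$.

\item We have $\FL=\nu-K$, where $\nu(v)\simeq\jp v$, $\nu(v)/|v|\to2\pi$, and $Kh=2Q_+(h,\mu)-Q_-(h,\mu)$ has the kernel
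\[
k(v,\eta)=\frac{4}{\sqrt{2\pi}\,|v-\eta|}\exp\Big(-\frac{[(v-\fu)\cdot(v-\eta)]^2}{2|v-\eta|^2}\Big)-2\pi|v-\eta|\mu(v).
\]
In $\cH$ the operator $\FL$ is self-adjoint, its null space is $\cN$, and
\begin{equation}\label{gap}
\langle\FL h,h\rangle_{\cH}\geq c_0\|\nu^{1/2}(\FI-\FP)h\|_{\cH}^2 .
\end{equation}
The symmetric kernel $\mu^{-1/2}(v)|k(v,\eta)|\mu^{1/2}(\eta)$ obeys Grad's estimates: it is $O(|v-\eta|^{-1}e^{-c|v-\eta|^2})$, and its integral in $\eta$ is $O(\jp v^{-1})$.

\item The gain term is smoothing \cite{BD}: $\|Q_+(G,G)\|_{H^1}\lesssim\|\jp v^4G\|_{L^2}^2$. A nonzero $0\leq G\in X_2$ with $G'G'_*=GG_*$ a.e.\ is a Maxwellian.

\item (H\"ormander \cite[Theorem 1.11]{Ho}.) If $|\{|m|>t\}|\lesssim t^{-2}$ for all $t>0$, then $m(D_x)$ is bounded from $L^p$ to $L^q$ when $2<q<\infty$ and $\frac1p=\frac12+\frac1q$.
\end{enumerate}

The next lemma is a finite rank version of the splitting used in \cite{GMM}.

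\begin{lemma}\label{split}
There are finitely many $e_i,\varphi_i\in C_c(\R^3)$ such that $Kh=K_sh+\sum_ie_i\int\varphi_ih\,dv$, where the operator $|K_s|$, whose kernel is the modulus of that of $K_s$, satisfies
\[
\big\||K_s|h\big\|_{X_3}\leq\tfrac9{10}\|\nu h\|_{X_3},\qquad
\big|\nu^{-1}|K_s|h\big|_{14}\leq\tfrac12|h|_{14},\qquad
\big\|\nu^{-1}|K_s|h\big\|_{\cH}\leq\tfrac12\|h\|_{\cH}.
\]
\end{lemma}

\begin{proof}
The weak form of $Q_\pm$ gives
\[
\int|k(v,\eta)|\jp v^3dv\leq\iint|(\eta-v_*)\cdot\omega|\,\mu(v_*)\big(\jp{\eta'}^3+\jp{v_*'}^3+\jp{v_*}^3\big)d\omega dv_* .
\]
Divided by $\nu(\eta)\jp\eta^3$, the right side tends to $\int_0^1(t^{3/2}+(1-t)^{3/2})dt=\frac45$ as $|\eta|\to\infty$. Next, the integral of $\jp\cdot^{-14}$ over a plane at distance $r$ from the origin is $\frac\pi6\jp r^{-12}$, and the plane in \eqref{Car} has $|v|-2|\eta|\leq r\leq|v|$. Hence
\begin{equation}\label{third}
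\lim_{|v|\to\infty}\frac{\jp v^{14}}{\nu(v)}\,2Q_+(\mu,\jp\cdot^{-14})(v)=\frac13,
\end{equation}
while the loss part of $K$ contributes $0$ to this limit.

Let $0\leq\theta_N(v,\eta)\leq1$ be continuous and symmetric, with compact support off the diagonal, and equal to $1$ if $|v|,|\eta|\leq N$ and $|v-\eta|\geq1/N$. For large $N$ the kernel $(1-\theta_N)k$ satisfies the three bounds with strictly smaller constants. Indeed, in the first bound large $\eta$ is covered by the limit $\frac45$, and for bounded $\eta$ the integral tends to $0$ uniformly, by the formula for $k$. The second bound follows in the same way from \eqref{third}, and the third from Grad's estimates and Schur's test. It remains to approximate $\theta_Nk$ uniformly by finite sums $\sum e_i(v)\varphi_i(\eta)$ with supports in a fixed compact set.
\end{proof}

All our problems will be reduced to the whole space, at the cost of a source
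\begin{equation}\label{source}
S=S_1(x,v)+|v_3|S_2(x',v)\boldsymbol\delta(x_3),\qquad \delta:=\sup_x|S_1|_{13}+\sup_{x'}|S_2|_{14}<\infty,
\end{equation}
supported in $|x|\leq2r_0$. Here $\boldsymbol\delta$ is the Dirac mass. We fix $\tau>0$ with $\tau|v|\leq\nu/4$, and put
\[
\cT g(x,v)=\int_0^\infty e^{-\nu(v)t}g(x-tv,v)dt .
\]
This operator inverts $v\cdot\nabla_x+\nu$ on bounded functions, and
\begin{equation}\label{TS}
|\cT S(x)|_{14}\lesssim\delta e^{-\tau|x|}.
\end{equation}

\section{Estimates from the entropy production}\label{E}

Let $\mathcal C_\Lambda$ be the set of functions $G(v)$ satisfying \eqref{class}, and let $M_G$ be the Maxwellian with the same mass, momentum and energy as $G$. Since $G$ is bounded and its mass is bounded below, so is its temperature. Thus the $M_G$ lie in a compact family of Maxwellians. In this section constants may depend on $\Lambda$, $r_0$ and $\mu$. We work with
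\[
\cD(G)=\iiint B\big(\sqrt{G'G_*'}-\sqrt{GG_*}\big)^2d\omega dv_*dv\leq D(G),
\]
which is bounded on $\mathcal C_\Lambda$. By the Cauchy-Schwarz inequality and \eqref{QY},
\begin{equation}\label{QL2}
\|Q(G,G)\|_{L^2_v}^2\lesssim\cD(G).
\end{equation}

\subsection{Distance to local equilibrium}
It is essential that the next estimate loses nothing in the exponent. Its first step adapts the relaxation estimate of Golse and Saint-Raymond \cite{GS}.

\begin{lemma}\label{coer}
For all $G\in\mathcal C_\Lambda$ we have $\|\sqrt G-\sqrt{M_G}\|_{L^2_v}^2\lesssim\cD(G)$.
\end{lemma}

\begin{proof}
Write $M=M_G$ and $\sqrt G=\sqrt M(1+\phi)$. Let $\|\cdot\|$ be the norm of $L^2(Mdv)$, let $\|\phi\|_*=\|\jp v^{1/2}\phi\|$, and let $\Pi$ be the orthogonal projection onto the collision invariants.

\smallskip\noindent{\it Step 1. Small $\|\phi\|$.} We have
\[
\phi'+\phi_*'-\phi-\phi_*=\frac{\sqrt{G'G_*'}-\sqrt{GG_*}}{\sqrt{MM_*}}-\phi'\phi_*'+\phi\phi_* .
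\]
Square this and integrate against $BMM_*$. By \eqref{gap} for $M$,
\[
\|\phi-\Pi\phi\|_*^2\lesssim\cD(G)+\|\phi\|^2\|\phi\|_*^2 .
\]
The equality of moments says that $\int M(2\phi+\phi^2)\psi\,dv=0$ for every collision invariant $\psi$. As $M\phi^2\leq G+M$ has a bounded moment of order $10$,
\[
\|\Pi\phi\|_*\lesssim\int M\phi^2\jp v^2dv\lesssim\|\phi\|^{8/5}.
\]
Thus $\|\phi\|_*\lesssim\cD(G)^{1/2}+\|\phi\|\|\phi\|_*+\|\phi\|^{8/5}$. This proves the lemma if $\|\phi\|\leq c_1$, for a small $c_1>0$.

\smallskip\noindent{\it Step 2. Compactness.} Since $\|\phi\|$ is bounded, it remains to show that $\cD(G_n)\to0$ implies $\|\phi_n\|\to0$. Write $Q_-(G_n,G_n)=\nu_nG_n$. The $\nu_n$ are uniformly Lipschitz, locally bounded, and bounded below. Along a subsequence they converge locally uniformly, and $Q_+(G_n,G_n)$ converges in $L^2_{loc}$ by (III). By \eqref{QL2} and \eqref{class}, $G_n=\nu_n^{-1}(Q_+-Q)(G_n,G_n)$ converges in $X_2$ to some $G$. Fatou's lemma gives $\cD(G)=0$. So $G=M_G=\lim M_{G_n}$, and $\|\phi_n\|^2\leq\|G_n-M_{G_n}\|_{X_0}\to0$.
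\end{proof}

Now let $F$ satisfy \eqref{class}, let $\mu$ be a fixed Maxwellian, and put
\[
f=F-\mu,\qquad n(x)=\|f(x)\|_{X_4},\qquad \cD(x)=\cD(F(x)).
\]
A Maxwellian depends smoothly on its five moments. Therefore Lemma \ref{coer} and the Cauchy-Schwarz inequality give
\begin{equation}\label{micro}
\begin{gathered}
\|F-M_F\|_{L^2_v}+\|F-M_F\|_{X_4}\lesssim\cD^{1/2},\\
n\lesssim|\FP f|+\cD^{1/2},\qquad \|\sqrt F-\sqrt\mu\|_{L^2_v}\lesssim n+\cD^{1/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{Hthm}
Let $h(F)=F\log(F/\mu)-F+\mu$ and $J=\int v\,h(F)dv$. Then
\begin{equation}\label{J}
|J|\lesssim n^{7/5}+\cD^{7/10}.
\end{equation}
If $F$ also solves \eqref{BE} in a $C^1$ domain $\Omega$ with inner normal $\mathbf n$, then for $0\leq\zeta\in C_c^\infty(\R^3)$,
\begin{equation}\label{Hloc}
\int_\Omega\zeta D(F)dx=\int_\Omega J\cdot\nabla\zeta\,dx+\int_{\partial\Omega}\zeta\,J\cdot\mathbf n\,dS .
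\end{equation}
\end{lemma}

\begin{proof}
We have
\[
h(F)\lesssim(\sqrt F-\sqrt\mu)^2\big(1+\log_+(F/\mu)\big)\lesssim\jp v^2(\sqrt F-\sqrt\mu)^2 .
\]
H\"older's inequality with the moment of order $10$ gives $|J|\lesssim\|\sqrt F-\sqrt\mu\|_{L^2_v}^{7/5}$, and \eqref{J} follows from \eqref{micro}.

Both $F$ and $v\cdot\nabla_xF$ are bounded. So $F$ has a trace, and Green's formula applies to
\[
v\cdot\nabla_x\beta_\iota(F)=Q(F,F)\log(F+\iota),\qquad \beta_\iota(t)=\int_0^t\log(s+\iota)ds .
\]
Test with $\zeta$ and let $\iota\downarrow0$. Since $|\beta_\iota(F)|+F|\log(F+\iota)|\lesssim\sqrt F$, all terms but the gain term converge by dominated convergence. The gain term converges monotonically, so $\zeta Q_+(F,F)\log F$ is integrable. The usual symmetrization is then legitimate, and gives $\int Q(F,F)\log F\,dv=-D(F)$. Adding the conservation laws, we obtain \eqref{Hloc}.
\end{proof}

\subsection{Convergence to a Maxwellian}
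In this subsection $F$ satisfies \eqref{class} on $\R^3$, $S$ is as in \eqref{source}, and
\begin{equation}\label{BES}
v\cdot\nabla_xF=Q(F,F)+S,\qquad \vep:=\|\cD\|_1^{1/2}+\delta<\infty .
\end{equation}
The following lemma is a Korn inequality for finite differences. For the role of Korn's inequality in the trend to equilibrium see \cite{DV}. A related transport estimate for $\log F$ on the torus appears in \cite{Lee}.

\begin{lemma}\label{Korn}
There is a Maxwellian $\mu$ such that, with $\Delta_hf=f(\cdot+h)-f$,
\begin{equation}\label{H1}
\|n\|_6\lesssim\vep+\vep^{1/3},\qquad \big\|\,\|\Delta_hf\|_{X_4}\big\|_2\lesssim\vep(1+|h|)\quad(h\in\R^3).
\end{equation}
\end{lemma}

\begin{proof}
Integrate \eqref{BES} along a line and use \eqref{QL2}. For $1\leq s\leq2$ this gives
\[
\int_{\R^3}\int_{|v|\leq1}|F(x+sv,v)-F(x,v)|^2dvdx\lesssim\vep^2 .
\]
By \eqref{micro} we may replace $F$ by $M_F$. We may then replace $M_F$ by its logarithm, since $M_F$ is bounded below for $|v|\leq1$. Write $\log M_F=\alpha+\beta\cdot v+\gamma|v|^2$, where $p=(\alpha,\beta,\gamma)$ is bounded. With $h=sv$ we find
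\[
\int_{|h|\leq1}\int_1^2\big\|\Delta_h\alpha+s^{-1}h\cdot\Delta_h\beta+s^{-2}|h|^2\Delta_h\gamma\big\|_2^2\,dsdh\lesssim\vep^2 .
\]
The functions $1,s^{-1},s^{-2}$ are linearly independent, so
\begin{equation}\label{sep}
\int_{|h|\leq1}\big(\|\Delta_h\alpha\|_2^2+\|h\cdot\Delta_h\beta\|_2^2+|h|^4\|\Delta_h\gamma\|_2^2\big)dh\lesssim\vep^2 .
\end{equation}
Given $\xi_0\neq0$, choose three independent vectors $h$ for which the integrand is finite and $e^{ih\cdot\xi_0}\neq1$. They show that the distribution $\widehat p$ is an $L^2$ function near $\xi_0$. Furthermore,
\[
\int_{|h|\leq1}|e^{ih\cdot\xi}-1|^2|h\cdot y|^2dh\gtrsim\min(1,|\xi|^2)|y|^2,\qquad y\in\mathbb C^3 .
\]
This follows from Taylor's formula for small $\xi$, from the Riemann-Lebesgue lemma for large $\xi$, and from continuity and positivity in between. The weights $1$ and $|h|^4$ satisfy the corresponding bounds. So \eqref{sep} and Plancherel's theorem yield
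\[
\int_{\xi\neq0}\min(1,|\xi|^2)|\widehat p|^2d\xi\lesssim\vep^2 .
\]
Separating $0<|\xi|\leq1$ from $|\xi|>1$, we write $p=p_\infty+p_1+p_2$. Here $p_\infty$ is a polynomial and, by the Sobolev and Bernstein inequalities,
\[
\|\nabla p_1\|_2+\|p_1\|_6+\|p_1\|_\infty+\|p_2\|_2\lesssim\vep .
\]
As $p$ is bounded, $p_\infty$ is constant. It lies in the closure of the range of $p$, and so defines a Maxwellian $\mu$. Also $\|p_2\|_\infty\lesssim1+\vep$. Thus \eqref{H1} holds for $M_F-\mu$, and then for $f$ by \eqref{micro}.
\end{proof}

From now on $\mu$ is this Maxwellian, normalized as in \eqref{mu}. We pass to uniform bounds in the manner of \cite{DHWY}.

\begin{lemma}\label{unif}
We have $\sup_{|x|>r}(n+|f|_5)\to0$ as $r\to\infty$. Also $\sup_x(n+|f|_5)\to0$ as $\vep\to0$, uniformly for fixed $\Lambda$ and $r_0$.
\end{lemma}

\begin{proof}
The equation reads $f=\cT\big(Q_+(f,F+\mu)-Q_-(f,F)+S\big)$. By \eqref{QY} and \eqref{Q0}, the collision terms are $O(n^{1/3}\jp v^{-6})$. With $\nu_0=\inf\nu$, we get from \eqref{TS} that
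\begin{equation}\label{mild}
|f(x,v)|\lesssim\jp v^{-6}\int_0^\infty e^{-\nu_0t}n(x-tv)^{1/3}dt+\delta e^{-\tau|x|}\jp v^{-14}.
\end{equation}
Integration in $v$ gives
\[
n^2\lesssim\|f\|_{X_0}\lesssim k_0*n^{1/3}+\delta e^{-\tau|x|},\qquad k_0(x)=\int_0^\infty e^{-\nu_0t}t^{-3}\jp{x/t}^{-6}dt .
\]
Approximate $k_0$ in $L^1$ by bounded functions of compact support. Since $n$ is bounded and obeys \eqref{H1}, both claims follow for $n$. Inserting this in \eqref{mild}, we obtain them for $f$, uniformly for bounded $v$. For large $v$ we use $\jp v^5|f|\lesssim\jp v^{-9}$.
\end{proof}

\section{The linearized problem}\label{L}

Let $\fu\neq0$. This section concerns the equation
\begin{equation}\label{lin}
v\cdot\nabla_xf+\FL f=g+S\quad\text{in }\R^3\times\R^3,\qquad \FP g=0,\quad\sup_x|g|_{13}<\infty,
\end{equation}
with $S$ as in \eqref{source}. We put $b=\int\FP S\,dx$, which agrees with \eqref{defb} for solutions of \eqref{BES}, and
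\[
f^\flat=\chi(D_x)f,\quad f^\sharp=f-f^\flat,\quad \varpi=\jp x^{-10},\quad \cM y(x)=\sup_{\tilde x}\frac{|y(\tilde x)|}{(1+|x-\tilde x|)^2}.
\]
Note that $\cM\cM=\cM$. We call $y$ \emph{band-limited} if $\widehat y$ is supported in the unit ball. In that case
\begin{equation}\label{band}
|y|+|\nabla y|\lesssim\varpi*|y|,\qquad \|\cM(|y|+|\nabla y|)\|_q\lesssim\|y\|_q\quad(2\leq q\leq\infty).
\end{equation}
The second bound holds because $[\cM(\varpi*|y|)]^q\lesssim\jp\cdot^{-4}*|y|^q$ for finite $q$.

\begin{theorem}\label{thmL}
Let $f$ solve \eqref{lin} with $\sup_x|f|_{14}<\infty$ and $\|f\|_{X_4}\in L^6_x$, and let $z=\FP f^\flat$.
\begin{enumerate}[(1)]
\item We have
\begin{equation}\label{L1}
|f-z|_{14}\lesssim\cM\big(|g|_{13}+|\nabla z|\big)+\delta\jp x^{-2}.
\end{equation}
\item There are a kernel $\cE$, a Schwartz function $\Phi$ with values in the bounded operators $X_3\to\cN^3$, and a Schwartz function $Z$ with seminorms $O(\delta)$, such that
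\begin{equation}\label{L2}
z=\cE*U,\qquad U=\check\chi b+\dv(Z+\Phi*g),
\end{equation}
provided $U\in L^p$ for some $1<p<2$. Convolution with $\cE$ is bounded from $L^p$ to $L^q$ for $2<q<\infty$, $\frac1p=\frac12+\frac1q$.
\item If $\|g\|_{X_3}\in L^p_x$ for some $1<p<2$, then
\begin{equation}\label{L3}
|z-Eb|\leq k_1*\|g\|_{X_3}+\delta k_1 .
\end{equation}
Here $k_1$ is a fixed function belonging to $L^s$ for all $s>\frac32$. Moreover $E\in L^q$ for all $q>2$, and
\begin{equation}\label{L4}
|E|\lesssim\jp x^{-1},\qquad |\nabla E|+k_1\lesssim\jp x^{-3/2}.
\end{equation}
\end{enumerate}
Conversely, for $g$ as in (3) there are a solution $f$ of \eqref{lin} and a band-limited $z$, both linear in $(g,S)$, which satisfy \eqref{L1} and \eqref{L3}.
\end{theorem}

\subsection{Low frequencies}

\begin{lemma}\label{Fred}
The operator $iv\cdot\xi+\FL$ is Fredholm of index zero from $X_4$ to $X_3$ and from $Y_{14}$ to $Y_{13}$. Its null space is $\cN$ if $\xi=0$, and $\{0\}$ if $\xi\in\R^3\setminus\{0\}$.
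\end{lemma}

\begin{proof}
By Lemma \ref{split}, $iv\cdot\xi+\nu-K_s$ is inverted by a Neumann series in both pairs of spaces, and the rest of the operator has finite rank. Note that $Y_{14}\subset X_4$. If $h\in X_4$ is in the null space, then
\[
h=(iv\cdot\xi+\nu-K_s)^{-1}\sum_ie_i\int\varphi_ih\,dv .
\]
The series also converges in $\cH$, so $h\in\cH$, and the equation gives $\nu h\in\cH$. Take the real part of the inner product with $h$. By \eqref{gap} we get $h\in\cN$, and then $(v\cdot\xi)h=0$.
\end{proof}

Since $\FP\FL=0$, it follows that $\FL$ is an isomorphism between the subspaces $\{\FP h=0\}$, in both pairs. Multiplication by $v$ is bounded from $X_4$ to $X_3$ and from $Y_{14}$ to $Y_{13}$. Hence
\[
\FG(\xi)=\big(\FL+i(\FI-\FP)v\cdot\xi\big)^{-1}(\FI-\FP),
\]
with the inverse taken on $\{\FP h=0\}$, is analytic near $\xi=0$ as an operator $X_3\to X_4$ and $Y_{13}\to Y_{14}$. On $\cN$ we set
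\[
\Sigma(\xi)=i\mathbf A(\xi)+\FP(v\cdot\xi)\FG(\xi)(v\cdot\xi)\FP=i\mathbf A(\xi)+\mathbf B(\xi)+O(|\xi|^3).
\]
The eigenvalues of the symmetric matrix $\mathbf A(\xi)$ are $\lambda_0=\fu\cdot\xi$ and $\lambda_\pm=\fu\cdot\xi\pm c_s|\xi|$. With $c=v-\fu$ and $e=\xi/|\xi|$, the eigenspaces are spanned by
\begin{equation}\label{eig}
\lambda_0:\ \ (|c|^2-5)\mu,\ \ (c\cdot e')\mu\ \ (e'\perp e);\qquad\quad \lambda_\pm:\ \ \Big(\frac{|c|^2}{\sqrt{15}}\pm c\cdot e\Big)\mu .
\end{equation}
Let $\Pi_j(e)$ be the eigenprojections, and define the locally Lipschitz function
\[
d(\xi)=\min_j|\lambda_j(\xi)|+|\xi|^2 .
\]

\begin{lemma}\label{symb}
For small $\xi\neq0$ we have $|\Sigma^{-1}|+|(i\mathbf A+\mathbf B)^{-1}|\lesssim d^{-1}$. Moreover,
\begin{equation}\label{vol}
|\{\xi:d(\xi)\leq t\}|\leq6\pi t^2/|\fu|\qquad(t>0).
\end{equation}
\end{lemma}

\begin{proof}
We first check the condition of Shizuta and Kawashima \cite{SK}. If $y=\Pi_jy$ and $\langle\mathbf By,y\rangle_\cH=0$, then $(\FI-\FP)(v\cdot\xi)y=0$. So $(v\cdot\xi)y=\lambda_jy$ for all $v$, and $y=0$. By compactness, $\Pi_j\mathbf B\Pi_j\gtrsim|\xi|^2\Pi_j$.

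Let $|y|=1$ and $\tilde y=\Sigma y$, and let $j$ minimize $|\lambda_j|$. The other eigenvalues have modulus at least $c_s|\xi|/2$. Projecting onto their eigenspaces gives
\[
|\xi|\,|y-\Pi_jy|\lesssim|\tilde y|+|\xi|^2 .
\]
Consequently
\[
\Pi_j\tilde y=(i\lambda_j+\Pi_j\mathbf B)\Pi_jy+O(|\xi||\tilde y|+|\xi|^3),\qquad\text{so that}\qquad d\,|\Pi_jy|\lesssim|\tilde y|+|\xi|^3 .
\]
Since $|\xi|^2\leq d\lesssim|\xi|$, these bounds give $d\lesssim|\tilde y|+d|\xi|$. Thus $d\lesssim|\tilde y|$ for small $\xi$. The same proof applies to $i\mathbf A+\mathbf B$.

If $d\leq t$, then $r=|\xi|\leq\sqrt t$. For given $r$, the cosine of the angle between $\xi$ and $\fu$ lies in one of three intervals of length $2t/(r|\fu|)$. The measure is therefore at most $3\int_0^{\sqrt t}2\pi r^2\frac{2t}{r|\fu|}dr$, which is \eqref{vol}.
\end{proof}

Fix $r_1<\frac14$ so small that the above holds for $|\xi|<3r_1$. We take $\chi$ supported in $|\xi|<r_1$, and a smooth radial $\tilde\chi$ equal to $1$ there and supported in $|\xi|<2r_1$. We say that $m(\xi)$ has \emph{order} $j$ if
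\[
|\partial^\alpha m|\lesssim d^{-j-|\alpha|}\qquad\text{for }|\alpha|\leq2,\quad0<|\xi|<2r_1 .
\]
Orders add under multiplication. As $|\xi|\leq d^{1/2}$, each $\xi_i$ has order $-\frac12$, and a smooth function which is $O(|\xi|^3)$ has order $-\frac32$. Differentiating the inverses, we see that $\Sigma^{-1}$ and $(i\mathbf A+\mathbf B)^{-1}$ have order $1$. By the resolvent identity, their difference has order $\frac12$.

\begin{lemma}\label{kernel}
Let $m$ have compact support in $|\xi|<2r_1$. If $m$ has order $1$, then $|\check m|\lesssim\jp x^{-1}$ and $\check m\in L^q$ for all $q>2$. If $m$ has order $\frac12$, then $|\check m|\lesssim\jp x^{-3/2}$ and $\check m\in L^s$ for all $s>\frac32$.
\end{lemma}

\begin{proof}
By \eqref{vol},
\[
\int_{d\leq t}d^{-l}d\xi\lesssim t^{2-l}\quad(0<l<2),\qquad \int_{d\geq t}d^{-l}d\xi\lesssim t^{2-l}\quad(l>2).
\]
Let $j$ be the order. Then $m\in L^p$ for $1\le p<2$, so $\check m\in L^q$ for $2<q\leq\infty$. For $|h|\leq1$ put $m_h=m(\cdot+h)-2m+m(\cdot-h)$. Let $C_0$ be a Lipschitz constant for $d$ on $|\xi|\leq3$. Where $d\geq2C_0|h|$, Taylor's formula gives $|m_h|\lesssim|h|^2d^{-j-2}$. On the rest of the support of $m_h$, the points $\xi,\xi\pm h$ lie in $\{d\leq3C_0|h|\}$. It follows that
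\[
\|m_h\|_1\lesssim|h|^{2-j},\qquad\text{and}\qquad \|m_h\|_2^2\lesssim|h|\quad\text{if }j=\tfrac12 .
\]
Now $\check m_h=2(\cos(h\cdot x)-1)\check m$. For $|x|\ge\pi$, the choice $h=\pi x/|x|^2$ gives the pointwise bounds. If $j=\frac12$, we also take $h$ of length $1/r$ along each coordinate axis and obtain $\int_{r\leq|x|\leq2r}|\check m|^2dx\lesssim r^{-1}$. For $s\leq2$ the $L^s$ norm on this annulus is then $O(r^{3/s-2})$. This is summable over dyadic $r$ if $s>\frac32$.
\end{proof}

\subsection{High frequencies}
The operator $\cU=\sum_{l\geq0}(\cT K_s)^l\cT$ inverts $v\cdot\nabla_x+\nu-K_s$. Indeed, by Lemma \ref{split} and the choice of $\tau$, the operator $\cT K_s$ has norm at most $\frac43\cdot\frac12$ for each of the norms $\sup_xe^{-\tau|x-x_0|}|\cdot|_{14}$, $x_0\in\R^3$. With \eqref{TS}, this also gives
\begin{equation}\label{U}
|\cU(g+S)|_{14}\lesssim\cM|g|_{13}+\delta\jp x^{-2}.
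\end{equation}
This bound does not use $\FP g=0$.

\begin{lemma}\label{Wiener}
The map $y=(y_i(x))\mapsto\big(\int\varphi_i\,\cU(\sum_jy_je_j)dv\big)_i$ is convolution with a matrix function $\Gamma\in L^1(e^{\tau|x|}dx)$. There is a matrix measure $W$ such that $\int\jp x^2d|W|<\infty$ and $\widehat W=(1-\chi)(I-\widehat\Gamma)^{-1}$.
\end{lemma}

\begin{proof}
The $l$-th term of $\cU$ contributes the image of an integrable density in the variables $(t_0,v_0,\dots,t_l,v_l)$ under the map $x=\sum t_iv_i$. This image is absolutely continuous. Its variation with weight $e^{\tau|x|}$ is $O((\frac23)^l)$, as above. So $\widehat\Gamma$ is smooth, and
\[
\widehat\Gamma_{ij}(\xi)=\int\varphi_i\,(iv\cdot\xi+\nu-K_s)^{-1}e_j\,dv .
\]
Suppose that $y=\widehat\Gamma(\xi)y$. Then $h=(iv\cdot\xi+\nu-K_s)^{-1}\sum y_je_j$ satisfies $\int\varphi_ih\,dv=y_i$ and $(iv\cdot\xi+\FL)h=0$. By Lemma \ref{Fred}, $I-\widehat\Gamma(\xi)$ is therefore invertible for $\xi\neq0$.

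We conclude as in Wiener's lemma. Let $\chi_N=\chi(\cdot/N)$ and $\Gamma_N=\Gamma-\check\chi_N*\Gamma$. For large $N$, $\Gamma_N$ has norm less than $1$ in the convolution algebra $L^1((1+|x|)^2dx)$. Choose $N'$ with $\chi_{N'}=1$ on the support of $\chi_N$. Then
\[
(1-\chi)(I-\widehat\Gamma)^{-1}=(1-\chi_{N'})\sum_{l\geq0}\widehat\Gamma_N^{\,l}+(\chi_{N'}-\chi)(I-\widehat\Gamma)^{-1},
\]
and the last term belongs to $C_c^\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thmL}}
Write $\tilde g=g+S$. Vector-valued integrals are taken in the spaces $X_j$.

\smallskip\noindent{\it Step 1. Proof of (1).} Let $y_i=\int\varphi_if\,dv$ and $\tilde y_i=\int\varphi_i\,\cU\tilde g\,dv$. Since $f=\cU(\sum y_je_j+\tilde g)$, we have $y=\Gamma*y+\tilde y$. By Lemma \ref{Wiener},
\begin{equation}\label{high}
y^\sharp=W*\tilde y,\qquad f^\sharp=\cU\Big(\sum_jy_j^\sharp e_j\Big)+(\cU\tilde g)^\sharp .
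\end{equation}
So \eqref{U} bounds $|f^\sharp|_{14}$ by the right side of \eqref{L1}. Next, applying $(\FI-\FP)\chi(D_x)$ to \eqref{lin}, we find
\begin{equation}\label{low}
f^\flat-z=(\chi\FG)(D_x)\tilde g-(\tilde\chi\FG)(D_x)(v\cdot\nabla z).
\end{equation}
Both operators have Schwartz kernels with values in the bounded operators $Y_{13}\to Y_{14}$. This proves \eqref{L1}.

\smallskip\noindent{\it Step 2. Proof of (2) and (3).} Apply $\FP\chi(D_x)$ to \eqref{lin} and insert \eqref{low}:
\begin{equation}\label{macro}
(\tilde\chi\Sigma)(D_x)z=\FP S^\flat+\dv(\Phi*\tilde g),\qquad \widehat\Phi=-\chi\,\FP v\,\FG .
\end{equation}
As $S$ has compact support, Taylor's formula for its Fourier transform shows that $\FP S^\flat-\check\chi b$ is the divergence of a Schwartz function with seminorms $O(\delta)$. Adding $\Phi*S$ to this function defines $Z$, and the right side of \eqref{macro} becomes $U$.

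Let $\widehat\cE=\tilde\chi\Sigma^{-1}$. The mapping property of $\cE$ follows from (IV) and Lemma \ref{symb}. By \eqref{macro}, the Fourier transform of $z-\cE*U$ is supported at the origin. Hence $z-\cE*U$ is a polynomial in $L^6+L^q$, and it vanishes. Under the assumption of (3) we have $U\in L^p$, and
\[
z-Eb=(\cE*\check\chi-E)b+\sum_i\partial_i\cE*(Z_i+\Phi_i*g).
\]
The symbols of $\cE*\check\chi-E$, $\nabla\cE$ and $\nabla E$ have order $\frac12$, and that of $E$ has order $1$. So Lemma \ref{kernel} gives (3), with $k_1=C(|\cE*\check\chi-E|+\varpi*|\nabla\cE|)$.

\smallskip\noindent{\it Step 3. Existence.} Define $z$ by \eqref{L2}, and then functions $f^\flat$, $y^\sharp$, $f^\sharp$ by \eqref{low} and \eqref{high}. Reversing the computation above, we see that $f^\flat$ solves the equation with source $\tilde g^\flat$. Also
\[
\Big(\int\varphi_if^\sharp dv\Big)_i=\Gamma*y^\sharp+\tilde y^\sharp=y^\sharp,
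\]
so $f^\sharp$ solves it with source $\tilde g^\sharp$. Their sum solves \eqref{lin}, and the estimates of Steps 1 and 2 apply to it unchanged. \qed

\section{Proof of Theorem \ref{thm1}}\label{M}

The main step is to pass from $L^6$ to every exponent above $2$.

\begin{lemma}\label{boot}
Let $F$ satisfy \eqref{class} on $\R^3$ and \eqref{BES}, and let its limit $\mu$ have $\fu\neq0$. Then $n\in L^q$ for all $q>2$, and $J\in L^{3/2}$. For fixed $\Lambda,r_0,\fu,q$ we have $\|n\|_q\to0$ as $\vep\to0$.
\end{lemma}

\begin{proof}
Put
\[
V=\cD^{1/2}+\|\nabla f^\flat\|_{X_4}+\|f^\sharp\|_{X_4}.
\]
The functions $\nabla f^\flat$ and $f^\sharp$ are integrals of the differences $\Delta_hf$ against Schwartz functions of $h$. So \eqref{H1} and \eqref{micro} give
\begin{equation}\label{V}
\|V\|_2\lesssim\vep,\qquad\|V\|_\infty\lesssim1,\qquad n+\|f^\flat\|_{X_4}\lesssim|z|+V .
\end{equation}
We apply Theorem \ref{thmL} with
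\[
g=Q(f,f)=Q(f^\flat,f^\flat)+Q(f^\sharp,f)+Q(f^\flat,f^\sharp).
\]
In $\dv(\Phi*g)$, we let the derivative fall on $f^\flat$ in the first term and on $\Phi$ in the other two. By \eqref{QX} and \eqref{V},
\[
U=\Theta(x)\big[\varpi*(V|z|)+\varpi*V^2+\delta\varpi\big]
\]
for some measurable $\cN$-valued $\Theta$ with $|\Theta|\lesssim1$. Since $z\in L^6$, we have $U\in L^{3/2}$, and \eqref{L2} holds.

Fix $2<q<\infty$ and let $\frac1p=\frac12+\frac1q$. Let $\bar z=z/|z|$ where $z\ne0$, and $\bar z=0$ elsewhere. For $r\geq0$ define a linear operator and a function by
\begin{align*}
\mathcal Vy&=\cE*\big(\Theta\,\varpi*(\mathbf 1_{|x|>r}V\,\bar z\cdot y)\big),\\
U_r&=\Theta\big[\varpi*(\mathbf 1_{|x|\leq r}V|z|)+\varpi*V^2+\delta\varpi\big].
\end{align*}
Then $z=\mathcal Vz+\cE*U_r$. We have $U_r\in L^1\cap L^\infty$, so $\cE*U_r\in L^q\cap L^6$. By H\"older's inequality and Theorem \ref{thmL}(2), the norms of $\mathcal V$ on $L^q$ and on $L^6$ are at most $C_q\|V\|_{L^2(|x|>r)}$. Choose $r$ so that this is at most $\frac12$. Then
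\[
z=\sum_{l\geq0}\mathcal V^l(\cE*U_r)
\]
in $L^6$, and the series also converges in $L^q$. Hence $z\in L^q$, and $n\in L^q$ by \eqref{V}. If $\vep$ is small we may take $r=0$, and then $\|n\|_q\lesssim\|V^2\|_p+\delta+\|V\|_q\to0$. Finally, \eqref{J} gives $|J|^{3/2}\lesssim n^{21/10}+\cD\in L^1$.
\end{proof}

Now let $F$ be as in Theorem \ref{thm1}.

\smallskip\noindent{\it Step 1. Reduction to the whole space.} Fix $G_0\in\mathcal C_\Lambda$ and a smooth $0\le\zeta\le1$ which vanishes near $|x|\leq r_0$ and equals $1$ for $|x|\geq2r_0$. Then $\tilde F=\zeta F+(1-\zeta)G_0$ satisfies \eqref{class} and \eqref{BES} with
\[
S=(v\cdot\nabla\zeta)(F-G_0)+\zeta Q(F,F)-Q(\tilde F,\tilde F).
\]
This source is of the form \eqref{source}, by \eqref{QY}. We write $F$ for $\tilde F$. Lemmas \ref{Korn} and \ref{unif} give the convergence to $\mu$. Assume now that $\fu\neq0$. Lemma \ref{boot} then gives the second part of \eqref{decay}.

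\smallskip\noindent{\it Step 2. Pointwise decay.} Write
\[
k_1*n^2(x)=\Big(\int_{|y|\leq|x|/2}+\int_{|y|>|x|/2}\Big)k_1(x-y)n(y)^2dy=:I_1+I_2 .
\]
Since $n\in L^q$ for all $q>2$, \eqref{L4} and H\"older's inequality give
\begin{equation}\label{I1}
I_1\lesssim\jp x^{-3/2}\int_{|y|\leq|x|/2}n^2dy\lesssim\jp x^{-4/3}.
\end{equation}
For $N\geq1$ let $w=\min(\jp x,N)$ and $A_N=\sup_xw|f|_{14}<\infty$. Then
\[
wI_2\lesssim A_N\|k_1\|_{5/3}\|n\|_{L^{5/2}(|y|>|x|/2)} .
\]
We have $w(x)\leq(1+|x-y|)w(y)$. Hence \eqref{L1}, \eqref{band} and \eqref{QY} yield
\[
A_N\lesssim1+\sup_xw|z|+\sup_x\big(w|f|_5|f|_{14}\big).
\]
On $|x|\leq r$, with $r\ge1$, the terms on the right are $O(r)$. On $|x|>r$ we use \eqref{L3}, \eqref{L4} and the bounds for $I_1,I_2$. The result is
\[
A_N\leq Cr+CA_N\Big(\|n\|_{L^{5/2}(|y|>r/2)}+\sup_{|x|>r}|f|_5\Big),
\]
with $C$ independent of $N$ and $r$. By Lemma \ref{unif} the last term is absorbed for large $r$. Letting $N\to\infty$ proves \eqref{decay}.

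\smallskip\noindent{\it Step 3. The remainder.} Let $2<q<s<3$. By \eqref{decay},
\[
I_2\leq\|k_1\|_{s'}\|n^2\|_{L^s(|y|>|x|/2)}\lesssim\jp x^{-2+q/s}.
\]
Take $q$ near $2$ and $s$ near $3$. With \eqref{I1} and \eqref{L3} we get $|z-Eb|\lesssim\jp x^{-\ell}$. By \eqref{band} and \eqref{L4}, the same bound holds for $\nabla z$. Since $|g|_{13}\lesssim\jp x^{-2}$, \eqref{L1} gives the pointwise part of \eqref{asym}.

Next, $k_1\in L^{5/3}\cap L^2$ and $n^2\in L^{10/9}$, so $z-Eb\in L^2$ by Young's inequality. Also $\nabla z\in L^2$ by \eqref{V}. Thus \eqref{L1} and \eqref{band} give $|f-Eb|_{14}\in L^2$.

\smallskip\noindent{\it Step 4. The wake.} Write $Eb=(\varrho+u\cdot c+\frac\theta2(|c|^2-3))\mu$, with $c=v-\fu$. Let $b_0,b',b_4$ be the moments of $b$ against $1$, $c$, $\frac12(|c|^2-3)$. The definition of $E$ means that
\begin{equation}\label{NSF}
\begin{cases}
\fu\cdot\nabla\varrho+\dv u=b_0\check\chi,\\
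\fu\cdot\nabla u+\nabla(\varrho+\theta)-\kappa_1(\Delta u+\frac13\nabla\dv u)=b'\check\chi,\\
\frac32\fu\cdot\nabla\theta+\dv u-\kappa_2\Delta\theta=b_4\check\chi,
\end{cases}
\end{equation}
where $\kappa_1,\kappa_2>0$ are the viscosity and the heat conductivity. Put $a=\frac25\kappa_2$ and $\mathfrak s=\frac32\theta-\varrho$. As $\sigma=b_4-b_0$, we find
\begin{align*}
(\fu\cdot\nabla-a\Delta)\mathfrak s&=\sigma\check\chi+a\Delta(\varrho+\theta)\\
&=\sigma\check\chi+a\,b'\cdot\nabla\check\chi-a\big(\fu\cdot\nabla-\tfrac43\kappa_1\Delta\big)\dv u .
\end{align*}
The symbol $m_0=(i\fu\cdot\xi+a|\xi|^2)^{-1}$ has order $1$, the symbol $(i\fu\cdot\xi+\frac43\kappa_1|\xi|^2)m_0$ has order $0$, and $\xi\cdot\widehat u$ has order $\frac12$. So $\widehat{\mathfrak s}-\sigma\chi m_0$ has order $\frac12$. The inverse transform of $(1-\chi)m_0$ decays rapidly for $|x|\geq1$. By Lemma \ref{kernel},
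\[
\mathfrak s=\sigma\check m_0+O(|x|^{-3/2}),\qquad \check m_0=\frac1{4\pi a|x|}e^{-(|\fu||x|-\fu\cdot x)/2a}.
\]
Finally, $\log(T^{3/2}/\rho)=\int\frac12(|c|^2-5)f\,dv+O(n^2)=\mathfrak s+O(|x|^{-\ell})$, by \eqref{decay} and \eqref{asym}. This proves \eqref{wake}. \qed

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{M2}

We extend a solution of \eqref{BE}, \eqref{BC} to $\R^3$ by $F(Rx,Rv)=F(x,v)$. Computing the jump across $x_3=0$, we see that the extension solves the equation in \eqref{BES} with
\begin{equation}\label{Sb}
S=|v_3|F_b(x',v_1,v_2,-|v_3|)\,\boldsymbol\delta(x_3).
\end{equation}
Conversely, a symmetric solution with this source satisfies \eqref{BC}. In particular, Theorem \ref{thm1} applies to the extension of a $D$-solution.

In all the cases of Theorems \ref{thm2} and \ref{thm3}, Lemma \ref{boot} gives $J\in L^{3/2}(\Omega)$. Let $\zeta_r=\zeta(\cdot/r)$, where $0\le\zeta\le1$ equals $1$ for $|x|\leq1$ and $0$ for $|x|\geq2$. Then $\int|J||\nabla\zeta_r|dx\lesssim\|J\|_{L^{3/2}(|x|>r)}\to0$. So no relative entropy enters from infinity, and \eqref{Hloc} becomes
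\begin{equation}\label{Hglob}
\int_\Omega D(F)dx=\int_{\partial\Omega}J\cdot\mathbf n\,dS .
\end{equation}

\subsection{Proof of Theorem \ref{thm2}}
For (1), the reflection reduces the half-space to $\R^3$. Then \eqref{Hglob} gives $D(F)=0$, so $Q(F,F)=0$. Thus $F$ is constant along lines. Since it tends to $\mu$, it equals $\mu$.

For (2), specular reflection makes the wall fluxes of $F$, $|v|^2F$ and $F\log F$ vanish. Also $\int_{\partial\Omega}\fu\cdot\mathbf n\,dS=0$. Since $-\log\mu=\frac12|v|^2-\fu\cdot v+\mathrm{const}$, the right side of \eqref{Hglob} equals $\fu\cdot\mathbf F$. By the conservation laws, the fluxes \eqref{defb} may be computed on $\partial\Omega$. This gives $\sigma=\fu\cdot\mathbf F$.

Suppose that $\int_\Omega D(F)dx=0$. Then $F(x,\cdot)$ is a Maxwellian for a.e.\ $x$, and $F$ is constant along lines in $\Omega$. Let $x_0$ maximize $\fu\cdot x$ on $\partial\Omega$, so that $\mathbf n(x_0)=\fu/|\fu|$. For $x\in\Omega$ near $x_0$ and $v$ in a narrow cone around $\fu$, the ray $\{x+tv:t>0\}$ lies in $\Omega$. So $F(x,v)=\mu(v)$ for these $v$, and hence for all $v$. The mass flux through the wall near $x_0$ is then $\fu\cdot\mathbf n\neq0$, a contradiction. \qed

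\subsection{Proof of Theorem \ref{thm3}}
\leavevmode

\smallskip\noindent{\it Step 1. Proof of (1).} Formula \eqref{solv} follows from \eqref{Sb}. By \eqref{asym}, $f\in L^2_{x,v}$ if and only if $Eb\in L^2$. So we must show that $Eb\in L^2$ forces $b=0$.

Projecting $(i\mathbf A+\mathbf B)\widehat Eb=b$ for small $\xi$, we get
\[
|\Pi_jb|\lesssim(|\lambda_j|+|\xi|^2)|\widehat Eb| .
\]
Let $e$ be a unit vector with $\lambda_j(e)=0$. In any cone around $e$, the part of a small sphere $|\xi|=r$ where $|\lambda_j|\leq r^2$ has solid angle $\gtrsim r$. If $\Pi_j(e)b\neq0$, it follows that $\|Eb\|_2^2\gtrsim\int_0r^{-4}\,r\,r^2dr=\infty$. Hence $\Pi_j(e)b=0$.

Take $j=0$ and all $e\perp\fu$. By \eqref{eig}, $b$ is orthogonal to $(|c|^2-5)\mu$ and to $c\mu$, so it is a multiple of $|c|^2\mu$. If the mass flux vanishes, then $b=0$. If $|\fu|\geq c_s$, then $\lambda_+(e)=0$ for some $e$, and $\Pi_+(e)b=0$ again gives $b=0$.

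\smallskip\noindent{\it Step 2. A Lipschitz estimate.} From now on $q=\frac{21}{10}$. Let $f_1,f_2$ satisfy
\begin{equation}\label{small}
\sup_x|f_i|_{14}+\big\|\,\|f_i\|_{X_4}\big\|_q\leq\eta,
\end{equation}
and let $g=Q(f_1,f_1)-Q(f_2,f_2)$, $S=0$. Then $\|g\|_{X_3}\in L^{q/2}$, and both $\sup_x|g|_{13}$ and $\|\,\|g\|_{X_3}\|_q$ are at most $C\eta\sup_x|f_1-f_2|_{14}$. Since $k_1\in L^{q'}$, any $\tilde f$ which obeys \eqref{L1} and \eqref{L3} with these data satisfies
\begin{equation}\label{Lip}
\sup_x|\tilde f|_{14}\leq C\eta\sup_x|f_1-f_2|_{14}.
\end{equation}

\smallskip\noindent{\it Step 3. Uniqueness in the large.} Let $F$ be a $D$-solution with constant $\Lambda$, and let $\delta\le1$. We have $\mu(Rv)=\mu(v)$, and $t\log t$ is $\frac12$-H\"older on bounded sets. So \eqref{Hglob} and \eqref{BC} give
\[
\int_{\R^3_+}D(F)dx=\iint_{v_3<0}|v_3|\,[h(F+F_b)-h(F)]\,dvdx'\lesssim\delta^{1/2}.
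\]
Thus $\vep\lesssim\delta^{1/4}$. By Lemmas \ref{unif} and \ref{boot}, $\sup_x(n+|f|_5)$ and $\|n\|_q$ tend to $0$ with $\delta$, uniformly in $F$. By \eqref{L1} and \eqref{QY},
\[
\sup_x|f|_{14}\lesssim\sup_xn+\sup_x|f|_5\,\sup_x|f|_{14}+\delta,
\]
so $\sup_x|f|_{14}$ tends to $0$ as well. Hence, if $\delta_0$ is small, any two such solutions satisfy \eqref{small} with $C\eta\leq\frac12$. Theorem \ref{thmL} applies to their difference, and \eqref{Lip} shows that they coincide.

\smallskip\noindent{\it Step 4. Existence.} Let $[f]=\|\cM|f|_{14}\|_q$. This norm controls the left side of \eqref{small}. Let $\Psi(f)$ be the solution of \eqref{lin} given by the last part of Theorem \ref{thmL}, with $g=Q(f,f)$ and $S$ as in \eqref{Sb}. By \eqref{L3} and Young's inequality, the associated $z$ satisfies $\|z\|_q\lesssim\delta+\|k_1\|_{q'}[f]^2$. Then \eqref{L1} and \eqref{band} give
\[
[\Psi(f)]\leq C_1(\delta+[f]^2).
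\]
For small $\delta$, therefore, $\Psi$ preserves the set $\{[f]\leq2C_1\delta\}$. This set is complete for the norm $\sup_x|\cdot|_{14}$ by Fatou's lemma, and $\Psi$ is a contraction for that norm by \eqref{Lip}. The fixed point $f$ tends to $0$ at infinity and satisfies $\sup_x|f|_{14}\leq C\delta$. Its reflection solves the same equation, so $f$ is symmetric by Step 2. Thus $F=\mu+f$ solves \eqref{BE}, \eqref{BC}.

We show that $F\geq0$. Let $F_\pm$ be the positive and negative parts of $F$, and let $A_-=\sup_x|F_-|_{14}$. The collision frequency of $F$ is at least $(1-C\delta)\nu$. Also $S\geq0$ and $Q_+(F,F)\geq-2Q_+(F_+,F_-)$. Integration along characteristics gives
\[
F_-(x,v)\leq\frac{2Q_+(\mu+C\delta\jp\cdot^{-14},\jp\cdot^{-14})(v)}{(1-C\delta)\nu(v)}\,A_- .
\]
But $F_-(x,v)=0$ unless $\mu(v)\leq C\delta$, which forces $|v|$ to be large. So \eqref{third} and \eqref{QY} give $A_-\leq\frac12A_-$ for small $\delta$. Hence $F\geq0$, and \eqref{class} holds with $\Lambda=2+|\mu|_{14}$.

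It remains to bound the entropy production. Use \eqref{Hloc} with the test function $\zeta_r^4$, together with \eqref{J} and $n\in L^{21/10}$. For $r\geq1$,
\[
\int\zeta_r^4D(F)dx\lesssim1+\frac1r\int_{|x|\leq2r}\big(n^{7/5}+\zeta_r^3\cD^{7/10}\big)dx\lesssim1+\Big(\int\zeta_r^4D(F)dx\Big)^{7/10}.
\]
Letting $r\to\infty$, we conclude that $F$ is a $D$-solution. \qed

\end{document}
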